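\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathit{id}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\QH}{\operatorname{QH}}
\newcommand{\Ho}{\operatorname{H}}
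\newcommand{\St}{\operatorname{St}}
\newcommand{\htop}{\operatorname{h}_{\mathit{top}}}

\begin{document}

\title[On the Generic Existence of Horseshoes]{On the Generic Existence
of Horseshoes for Hamiltonian Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that on an arbitrary closed symplectic manifold, a
$C^\infty$-generic Hamiltonian diffeomorphism has a transverse
homoclinic orbit to each of its hyperbolic periodic orbits of period
greater than one. We deduce that the topological entropy is positive on
a $C^\infty$-open and dense set of Hamiltonian diffeomorphisms for a
large class of closed manifolds of all dimensions. This class contains
all symplectically aspherical, Calabi--Yau and monotone manifolds, and
every manifold with non-zero odd homology or of dimension not divisible
by four. In the aspherical and monotone cases it follows that the Floer
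barcode generically grows exponentially. The proof compares the Floer
complexes of two consecutive iterates along a monotone family of
Hamiltonians.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper is concerned with how complicated a typical Hamiltonian
diffeomorphism $\varphi$ of a closed symplectic manifold is, where
``typical'' refers to the $C^\infty$-topology.

One measure of complexity, studied by \c{C}ineli, Ginzburg and G\"urel
in \cite{CGG:Entropy,CGG:Growth}, is the number $b_\eps(\varphi^k)$ of
bars longer than $\eps$ in the Floer barcode of $\varphi^k$. Its
exponential growth rate leads to the barcode entropy $\hbar(\varphi)$;
see \cite{CGGM} for a survey. This invariant is squeezed between the
entropy of any hyperbolic set of $\varphi$ and the topological entropy
$\htop(\varphi)$. It is observed in \cite{CGG:Growth} that on surfaces
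the barcode of a generic map grows exponentially. The input there is a
theorem of Le Calvez and Sambarino, \cite{LCS}, according to which a
generic area-preserving map has a horseshoe. In higher dimensions this
input has been missing.

The underlying question is much older than Floer theory. Poincar\'e
expected every hyperbolic periodic orbit of a typical conservative
system to have homoclinic orbits. In the $C^1$-topology this was
confirmed by Takens, \cite{Ta}, and Xia, \cite{Xi96}. In the
$C^\infty$-topology, where no general closing or connecting lemma is
available, it is known for surfaces thanks to the work of Robinson,
Pixton, Oliveira, Xia, and Le Calvez and Sambarino,
\cite{Ro73,Pi,Ol,Xi06,LCS}. These proofs rest on plane topology. The
results in the literature beyond dimension two that we are aware of
apply to special systems: for instance, maps near a non-hyperbolic
periodic point, \cite{Ar}, partially hyperbolic maps with
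two-dimensional center, \cite{Zh}, or Hamiltonians with prescribed
growth at infinity, \cite{HW,CiSe}.

Here we show that Poincar\'e's expectation is correct for Hamiltonian
diffeomorphisms of every closed symplectic manifold, with the possible
exception of finitely many fixed points of a special kind (Theorem
\ref{thm:homoclinic}). For generic symplectomorphisms of $\T^{2n}$
isotopic to the identity there are no exceptions at all (Theorem
\ref{thm:torus}). It follows that horseshoes, and hence positive
entropy, are present on an open and dense set of Hamiltonian
diffeomorphisms for all manifolds outside a rather narrow class
(Theorem \ref{thm:entropy}). For every manifold on which barcode
entropy is defined in \cite{CGG:Growth}, the barcode generically grows
exponentially (Corollary \ref{cor:barcode}).

The idea of the proof is as follows. Let $O$ be a hyperbolic orbit of
period $p>1$. Increase the Hamiltonian everywhere except along $O$. The
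action of $O$ stays put, while the action of any other periodic orbit
grows at a speed comparable to the time this orbit spends away from
$O$. If no homoclinic orbit appears in the process, this time is large
for all orbits of large period. Now take a large $k$ divisible by $p$.
The barcode of $\varphi^{k+1}$ moves fast in its entirety, since $O$
does not contribute to it. The barcode of $\varphi^k$ has an end point
which does not move. However, the Hofer distance between $\varphi^k$
and $\varphi^{k+1}$ is bounded independently of $k$, and these three
facts are incompatible.

Several ingredients have antecedents. Extracting a bound on a
derivative from a monotone family of critical values is the device of
Struwe, \cite{St}, familiar from the almost existence theorem,
\cite{HZ}. Monotone perturbations also drive the strong closing lemmas
of Irie, \cite{Ir}, and of \c{C}ineli and Seyfaddini, \cite{CS}. The
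Floer-theoretic isolation of a hyperbolic orbit was first exploited by
Ginzburg and G\"urel, \cite{GG:hyperbolic}, and nearby iterates are
compared in G\"urel's work on non-contractible orbits, \cite{Gu}. The
topological conditions (i)--(iii) of Theorem \ref{thm:entropy} are those
under which Sugimoto, \cite{Su}, proved the generic existence of
infinitely many periodic points. For monotone manifolds we also use the
quantum Steenrod square, whose application to maps with finitely many
periodic points goes back to \cite{Sh,CGG:Steenrod}.

We prove only the existence of homoclinic orbits, and not their density
in the invariant manifolds, which Poincar\'e also expected. The cases
left open are listed in Remark \ref{rmk:open}.

\section{Definitions and results}
\label{sec:results}

\subsection{Hyperbolic orbits and their types}
\label{sec:def}

In what follows, $(M^{2n},\omega)$ is a closed connected symplectic
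manifold, $n\geq 1$, and all maps are $C^\infty$-smooth. A Hamiltonian
$H$ is a function on $S^1\times M$, where $S^1=\R/\Z$, unless another
period is indicated. Its vector field is given by $i_{X_H}\omega=-dH$,
its flow is $\varphi_H^t$, $t\in\R$, and $\varphi_H=\varphi_H^1$. A
\emph{trajectory} is a curve $t\mapsto\varphi_H^t(z)$. We set
\[
\|H\|=\int\max_M|H_t|\,dt,
\]
where the integral is over one period.

The group $\Ham(M)$ carries the $C^\infty$-topology. It is closed in the
group of symplectomorphisms, \cite{On}, and hence is a Baire space. A
property is \emph{generic} if it holds on a countable intersection of
open and dense sets. For instance, a generic map is \emph{strongly
non-degenerate}, i.e., all of its iterates are non-degenerate;
\cite{Ro70}.

Let $N\geq 0$ generate the group
$\langle c_1(TM),\pi_2(M)\rangle\subset\Z$. A non-degenerate periodic
trajectory $y$ with linearized return map $A$ is \emph{even} if
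$(-1)^n\det(\id-A)>0$, and \emph{odd} otherwise. When $y$ is
contractible, its parity is refined by the Conley--Zehnder index
$\mu(y)\in\Z/2N\Z$. We normalize the index so that the Floer homology in
degree $j$ is the sum of the groups $\Ho_i(M)$ with $i\equiv j+n$ modulo
$2N$. By the \emph{type} of $y$ we mean its free homotopy class
together with its parity and, in the contractible case, its index. A
hyperbolic $y$ is even exactly when $A$ preserves the orientation of the
unstable subspace. If, in addition, $y$ is contractible, then
$\mu(y^k)=k\mu(y)$; see \cite{SZ}.

\begin{Definition}
\label{def:neutral}
A hyperbolic periodic orbit $O$ of $\varphi=\varphi_H$ is \emph{neutral
for $H$} if it consists of a single fixed point $x$ and the loop
$\varphi_H^t(x)$, $t\in S^1$, has the following three properties: it is
even; it is zero in $\Ho_1(M;\Z)$; and, if it is contractible, its index
is zero in $\Z/2N\Z$. We call $O$ \emph{neutral} if it is neutral for
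every $H$ generating $\varphi$.
\end{Definition}

The point of the definition is that for a hyperbolic fixed point $x$
which is not neutral for $H$, the iterated loops $x^k$ and $x^{k+1}$
have different types for all $k$.

A point $z\notin O$ is \emph{homoclinic} to $O$ if $\varphi^j(z)$
approaches $O$ as $j\to\pm\infty$. It is \emph{transverse} if the stable
and unstable manifolds of $O$ meet transversely at $z$. Having such a
point is a $C^1$-open condition. By the inclination lemma and the
Birkhoff--Smale theorem, a transverse homoclinic point gives rise to a
\emph{horseshoe}. This is a compact locally maximal hyperbolic set on
which the entropy is positive and the number of periodic points grows
exponentially; see \cite[Chap.\ 6]{KH}.

\subsection{Generic existence of homoclinic orbits}
\label{sec:generic}

Our first result requires no assumptions on $M$.

\begin{Theorem}
\label{thm:homoclinic}
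For a $C^\infty$-generic Hamiltonian diffeomorphism of a closed
symplectic manifold, every hyperbolic periodic orbit which is not a
neutral fixed point has a transverse homoclinic point. In particular,
this is so for every hyperbolic orbit of minimal period greater than
one.
\end{Theorem}

On a torus, the freedom to vary the flux eliminates the exception. The
following extends the theorem of Oliveira, \cite{Ol}, for maps isotopic
to the identity, from $\T^2$ to all dimensions.

\begin{Theorem}
\label{thm:torus}
Equip $\T^{2n}=\R^{2n}/\Z^{2n}$ with any constant symplectic form. For a
$C^\infty$-generic element of the identity component $\Symp_0(\T^{2n})$
of the symplectomorphism group, every hyperbolic periodic orbit has a
transverse homoclinic point.
\end{Theorem}

Neither theorem asks the symplectic form to be rational. Thus they apply
to the tori on which Herman, \cite{He}, disproved the smooth closing
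lemma.

\subsection{Entropy and the growth of the barcode}
\label{sec:entropy}

Denote by $\CH\subset\Ham(M)$ the set of maps which have a hyperbolic
periodic orbit with a transverse homoclinic point. This set is
$C^1$-open, and $\htop>0$ on $\CH$.

\begin{Theorem}
\label{thm:entropy}
The set $\CH$ is $C^\infty$-dense in $\Ham(M)$, provided that at least
one of the following conditions holds:
\begin{itemize}
\item[(i)] $n$ is odd;
\item[(ii)] $\Ho_{\mathit{odd}}(M;\Q)\neq 0$;
\item[(iii)] $N\neq 1$;
\item[(iv)] $[\omega]=\kappa\,c_1(TM)$ on $\pi_2(M)$ for some
$\kappa\in\R$.
\end{itemize}
Moreover, for every closed $M$, a strongly non-degenerate map outside
the closure of $\CH$ has finitely many periodic points, and all of them
are neutral hyperbolic fixed points.
\end{Theorem}

Note that (iii) includes the case $N=0$, and thus all symplectically
aspherical and Calabi--Yau manifolds.

Suppose now that $M$ is monotone, i.e., (iv) holds with $\kappa\geq 0$.
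Recall from \cite{CGG:Entropy} that
\[
\hbar(\varphi)=\lim_{\eps\searrow 0}\,\limsup_{k\to\infty}
\frac{\log^+ b_\eps(\varphi^k)}{k},
\]
where the barcode is taken over all free homotopy classes. By
\cite[Thm.\ B]{CGG:Entropy}, $\hbar(\varphi)\geq\htop(\varphi|_K)$ for
every compact hyperbolic set $K$. Taking for $K$ a horseshoe, we obtain
the following.

\begin{Corollary}
\label{cor:barcode}
Let $M$ be a closed monotone or symplectically aspherical manifold of
any dimension. Then $\hbar(\varphi)>0$ for all $\varphi$ in a
$C^\infty$-open and dense subset of $\Ham(M)$.
\end{Corollary}

\begin{Remark}[What remains open]
\label{rmk:open}
We do not know whether neutral fixed points have to be excluded in
Theorem \ref{thm:homoclinic}; on surfaces they need not be, \cite{LCS}.
Theorem \ref{thm:entropy} does not settle the case of a manifold failing
all of (i)--(iv), e.g., a non-monotone blow-up of $\mathbb{CP}^2$. For
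such a manifold, the last assertion of the theorem shows that $\CH$ is
dense if and only if a generic Hamiltonian diffeomorphism has infinitely
many periodic points.
\end{Remark}

\subsection{Almost existence}
\label{sec:almost}

The theorems above are derived from a quantitative statement about
explicit one-parameter families. Let $O$ be a hyperbolic periodic orbit
of $\varphi_H$, and let
\[
\Gamma=\big\{\big(t,\varphi_H^t(x)\big)\mid t\in\R,\ x\in O\big\}
\subset S^1\times M
\]
be its graph. Pick any smooth function $G\geq 0$ on $S^1\times M$ with
$G^{-1}(0)=\Gamma$, and set
\[
H^s=H+sG\quad\text{and}\quad\varphi_s=\varphi_{H^s}.
\]
Since $dG=0$ along $\Gamma$, the trajectories through $O$ do not depend
on $s$. Fix a compact interval $I=[a,b]$, containing $0$ in its
interior, such that $O$ is hyperbolic for all $s\in I$. Define
\[
\tau(s)=\inf_z\int_{-\infty}^{\infty}
G_t\big(\varphi_{H^s}^t(z)\big)\,dt,
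\]
where $z$ ranges over the points homoclinic to $O$ under $\varphi_s$, and
$\tau(s)=\infty$ when there are none. One can think of $\tau(s)$ as the
duration of the shortest homoclinic excursion.

\begin{Theorem}
\label{thm:almost}
If $O$ is not neutral for $H$, then
\[
\int_I\tau(s)\,ds\leq 36\,\max_{s\in I}\|H^s\|.
\]
In particular, $\varphi_s$ has a point homoclinic to $O$ for almost every
$s\in I$.
\end{Theorem}

\begin{Remark}
The theorem is a $C^\infty$ connecting lemma with a rate: for small
$\eps>0$, there is an $s$ with $|s|\leq\eps$ and $\tau(s)=O(1/\eps)$.
The perturbation can be made local, by taking $G\equiv 1$ outside a small
neighborhood of $\Gamma$. One cannot replace ``almost every'' by
``every'': on a surface, all separatrices of $O$ may run into other
periodic orbits.
\end{Remark}

\section{Proofs}
\label{sec:proofs}

We recall the necessary Floer theory in Section \ref{sec:floer} and prove
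Theorem \ref{thm:almost} in Sections
\ref{sec:excursions}--\ref{sec:pf-almost}. The other theorems are
deduced from it in Sections \ref{sec:pf-generic}--\ref{sec:monotone}.

\subsection{Floer complexes and continuation maps}
\label{sec:floer}

Let $\Lambda$ be the universal Novikov field over $\Q$. It consists of
the sums $\sum c_jT^{a_j}$ with $c_j\in\Q$ and $a_j\to\infty$. Let $\nu$
be its valuation, i.e., the least exponent, with $\nu(0)=\infty$. For a
vector or a matrix over $\Lambda$, we let $\nu$ be the minimum over the
entries, so that $\nu(AB)\geq\nu(A)+\nu(B)$. We write $A\equiv B$ when
$\nu(A-B)>0$.

Fix a circle $S$ of any length and an $\omega$-compatible almost complex
structure $J$. Fix also a non-decreasing function
$\beta\colon\R\to[0,1]$ equal to $0$ near $-\infty$ and to $1$ near
$+\infty$. Let $F$ and $F'$ be non-degenerate Hamiltonians on
$S\times M$. A \emph{solution from $F$ to $F'$} is a map
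$u\colon\R\times S\to M$ satisfying
\[
\p_ru+J\big(\p_tu-X_{(1-\beta(r))F+\beta(r)F'}(u)\big)=0
\]
and asymptotic to periodic trajectories $y$ of $F$ at $-\infty$ and $y'$
of $F'$ at $+\infty$. When $F=F'$, this is a Floer cylinder. Its energy
is $E(u)=\iint|\p_ru|^2\,dt\,dr$, and its \emph{topological energy} is
\begin{equation}
\label{eq:energy}
\begin{aligned}
\CE(u)&:=\int u^*\omega+\int_SF_t(y(t))\,dt-\int_SF'_t(y'(t))\,dt\\
&\phantom{:}=E(u)+\int_\R\beta'(r)\int_S(F_t-F'_t)\big(u(r,t)\big)
\,dt\,dr.
\end{aligned}
\end{equation}
A \emph{broken solution} is a finite chain with matching ends, formed by
Floer cylinders for $F$, one solution from $F$ to $F'$, and Floer
cylinders for $F'$, with finitely many $J$-holomorphic spheres attached.
Both energies are extended by additivity, a sphere contributing its
area. By \eqref{eq:energy}, we always have $\CE\geq E-\|F-F'\|$, and
$\CE\geq E$ when $F\geq F'$.

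The Floer complex $\CF(F)$ is the $\Lambda$-vector space whose basis is
the set of all $S$-periodic trajectories of $F$. For a basis element
$y$, we denote by $y^*$ the corresponding coordinate functional. We use
the following standard properties.

\begin{itemize}
\item[(F1)] The differential $\p$ reverses parity. If $T^c$ occurs in
$(y')^*\p y$, then there is a broken Floer cylinder from $y$ to $y'$ of
energy $c$. In particular, $\nu(\p)>0$.

\item[(F2)] There are chain maps $\Phi_{F,F'}\colon\CF(F)\to\CF(F')$
which preserve types, with $\Phi_{F,F}=\id$. If $T^c$ occurs in
$(y')^*\Phi_{F,F'}y$, then there is a broken solution from $y$ to $y'$ of
topological energy $c$. In particular,
$\nu(\Phi_{F,F'})\geq-\|F-F'\|$.

\item[(F3)] We have $\Phi_{F',F''}\Phi_{F,F'}-\Phi_{F,F''}=\p h+h\p$ for
some linear map $h$ with $\nu(h)\geq-\|F-F'\|-\|F'-F''\|$.

\item[(F4)] The homology of the contractible part of $\CF(F)$ is
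$\Ho_*(M;\Lambda)$, graded as in Section \ref{sec:def}.
\end{itemize}

For a general closed $M$, the construction uses virtual fundamental
classes, \cite{FO,LT}. We have in mind the version in
\cite[Sect.\ 10]{Pa}, with solutions weighted by $T^{\CE}$ as in
\cite[Sect.\ 3]{Va}. With these weights no cappings are involved, and
all free homotopy classes are treated alike. The support conditions in
(F1) and (F2) say that an empty compactified moduli space is counted
with coefficient zero. The bound in (F3) is the energy identity applied
to the homotopies $F+\beta_1(r)(F'-F)+\beta_2(r)(F''-F')$, where
$\beta_1$ and $\beta_2$ increase from $0$ to $1$.

\subsection{Excursions}
\label{sec:excursions}

From here through Section \ref{sec:pf-almost} we work in the setting of
Theorem \ref{thm:almost}. The first step is purely dynamical.

\begin{Lemma}
\label{lemma:excursion}
The function $\tau\colon I\to(0,\infty]$ is lower semi-continuous and
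bounded away from zero. Let $f$ be a continuous function on $I$ with
$f<\tau$. Then for all sufficiently large $k$ and all $s\in I$, every
$k$-periodic trajectory $y$ of $H^s$ with $y(0)\notin O$ satisfies
\[
\int_0^kG_t(y(t))\,dt>f(s).
\]
\end{Lemma}

\begin{proof}
By hyperbolicity and the compactness of $I$, there is an open
neighborhood $U$ of $O$ such that, for each $s\in I$, every orbit of
$\varphi_s$ other than $O$ leaves $U$. After an integer shift of time, a
trajectory not passing through $O$ therefore satisfies $y(0)\notin U$.
The integral of $G$ along such trajectories over $[0,1]$ is bounded away
from zero, and hence so is $\tau$.

Let $s_i\to s$ and $R_i\to\infty$, and let $y_i$ be trajectories of
$H^{s_i}$ such that
\[
y_i(0)\notin U\quad\text{and}\quad
\limsup_{i\to\infty}\int_{-R_i}^{R_i}G_t(y_i(t))\,dt\leq C<\infty.
\]
We claim that $\tau(s)\leq C$. Indeed, a subsequence of $y_i$ converges,
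uniformly on compact sets, to a trajectory $y$ of $H^s$ with
$y(0)\notin U$ and $\int_\R G_t(y(t))\,dt\leq C$. The integrand is
non-negative and uniformly continuous, and so it tends to zero as
$|t|\to\infty$. Since $G^{-1}(0)=\Gamma$, the point $y(0)$ is homoclinic
to $O$, and the claim follows.

Applying the claim to homoclinic trajectories which nearly realize
$\tau(s_i)$, we see that $\tau$ is lower semi-continuous. If the last
assertion failed for periods $k_i\to\infty$ and parameters $s_i\to s$,
the claim with $R_i=k_i/2$ would give $\tau(s)\leq f(s)$.
\end{proof}

By the lemma, $\tau$ is an increasing pointwise limit of continuous
functions $f$ with $0<f<\tau$. Fix such a function $f$ and a number
\[
D>3\max_{s\in I}\|H^s\|.
\]
By monotone convergence, Theorem \ref{thm:almost} will follow once we
show that
\begin{equation}
\label{eq:goal}
\int_If(s)\,ds\leq 12D.
\end{equation}

Let $p$ be the minimal period of $O$. Fix a multiple $k\geq 2$ of $p$ so
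large that Lemma \ref{lemma:excursion} applies to both $k$ and $k+1$.
The constants below may depend on $k$, but $D$ does not.

We place the two iterates on the same circle $S=\R/(k+1)\Z$. Choose a
diffeomorphism $\lambda$ of $\R$ with $\lambda(t+k+1)=\lambda(t)+k$ and
$\lambda(t)=t$ on $[0,k-1]$. For a one-periodic Hamiltonian $K$, define
two Hamiltonians on $S\times M$ by
\[
K^+_t=K_t\quad\text{and}\quad K^-_t=\lambda'(t)K_{\lambda(t)}.
\]
They generate $\varphi_K^{k+1}$ and $\varphi_K^k$, respectively. The
$S$-periodic trajectories of $K^-$ are the loops $y\circ\lambda$, where
$y$ is a $k$-periodic trajectory of $K$. The operations
$K\mapsto K^\pm$ are linear and order preserving. Since $K^+$ and $K^-$
differ only for $t\in[k-1,k+1]$, and $\lambda$ maps this interval onto
$[k-1,k]$, we have
\begin{equation}
\label{eq:distance}
\|K^+-K^-\|\leq 3\|K\|.
\end{equation}

Let $X^\pm$ be the set of $S$-periodic trajectories of $(H^s)^\pm$ which
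come from $O$. These loops are hyperbolic, and neither they nor their
types depend on $s\in I$. The set $X^-$ consists of $p$ loops of the same
parity. The hypothesis that $O$ is not neutral for $H$ is used only
through the following fact:
\begin{equation}
\label{eq:types}
\text{no element of $X^+$ has the same type as an element of $X^-$.}
\end{equation}
Indeed, if $p>1$, then $p$ does not divide $k+1$, and $X^+$ is empty. If
$p=1$, this is the observation following Definition \ref{def:neutral}.

For a loop $\gamma\colon S\to M$, set
\[
\CG^\pm(\gamma)=\int_SG^\pm_t(\gamma(t))\,dt.
\]
Then $\CG^\pm=0$ on $X^\pm$, while $\CG^\pm>f(s)$ on all other
$S$-periodic trajectories of $(H^s)^\pm$ by Lemma
\ref{lemma:excursion}.

\subsection{Small steps}
\label{sec:steps}

Call a one-periodic Hamiltonian $K$ \emph{admissible} if $K^+$ and $K^-$
are non-degenerate and $K$ agrees near $\Gamma$ with $H^s$ for some
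$s\in I$. We measure distances between Hamiltonians by a metric inducing
the $C^\infty$-topology.

\begin{Lemma}
\label{lemma:low}
There exist $e>0$ and $\delta>0$ with the following property. Let
$s\in I$, and let $K$ and $K'$ be admissible and $\delta$-close to
$H^s$. Then every broken solution from $K^\pm$ to $(K')^\pm$ with $E<e$
satisfies one of the two conditions:
\begin{itemize}
\item[(a)] both of its ends are the same loop $x\in X^\pm$, and $\CE=0$;
\item[(b)] neither end is in $X^\pm$, and
$\CG^\pm\big(u(r,\cdot)\big)>f(s)$ for every cylinder $u$ of the chain
and every $r\in\R$.
\end{itemize}
\end{Lemma}

\begin{proof}
We fix the sign and omit it from $X^\pm$ and $\CG^\pm$. For $x\in X$, let
$V_x$ be the open ball about $x$ in $C^0(S,M)$ of a small radius, less
than the injectivity radius of $M$. We can assume that the closures of
these balls are disjoint and that $\CG<\min f$ on them. The loop $x$ is
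non-degenerate for all $s\in I$. Hence we can also assume that, once
$\delta$ is small, $x$ is the only periodic trajectory of $K^\pm$ or
$(K')^\pm$ in $\overline{V}_x$. Set $W_s=\{\CG>f(s)\}$. Take $e$ smaller
than the area of any non-constant $J$-holomorphic sphere.

We claim that if $e$ and $\delta$ are small enough, then for every
unbroken solution $u$ with $E(u)<e$, each loop $u(r,\cdot)$ lies in
$W_s$ or in one of the balls $V_x$. Assume not. Then there are
$s_i\to s$, Hamiltonians $K_i,K_i'\to H^s$, and solutions $u_i$ with
$E(u_i)\to 0$, such that some loop $u_i(r_i,\cdot)$ lies neither in
$W_{s_i}$ nor in any $V_x$. No bubbling is possible. Hence a subsequence
of $u_i(\cdot+r_i,\cdot)$ converges in $C^\infty_{\mathit{loc}}$ to a
solution of zero energy, i.e., to a periodic trajectory $y$ of
$(H^s)^\pm$. Either $y\in X$ or $\CG(y)>f(s)$, and both options
contradict the choice of $r_i$.

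The sets $V_x$ and $W_s$ are open and disjoint, so the whole path
$r\mapsto u(r,\cdot)$ lies in one of them. If it lies in $V_x$, then
both ends of $u$ are $x$, and $u$ is homotopic relative to its ends to
the constant cylinder. Since $K=K'$ on $\Gamma$, we get $\CE(u)=0$. If it
lies in $W_s$, then $\CG\geq f(s)>0$ at the ends, and they are not in
$X$.

This dichotomy applies, in particular, to Floer cylinders for $K^\pm$
and for $(K')^\pm$. A broken solution with $E<e$ contains no spheres,
and cylinders of the two kinds cannot share an end. The lemma follows.
\end{proof}

Consider now a partition $b=s_0>s_1>\dots>s_m=a$ of $I$, and set
\[
\Delta_j=s_j-s_{j+1}\quad\text{and}\quad w_j=\tfrac12f(s_j)\Delta_j.
\]

\begin{Lemma}
\label{lemma:approx}
There are admissible Hamiltonians $K_j$, arbitrarily close to
$H^{s_j}$, such that $K_j-K_{j+1}\geq\frac12\Delta_jG$ for all $j$.
\end{Lemma}

\begin{proof}
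Let $s=s_j$. The orbit $O$ is isolated among the points of period $k$ or
$k+1$. Hence the graphs of all other trajectories of $H^s$ of these
periods form a compact set $Z\subset S^1\times M$ disjoint from $\Gamma$.
Choose a function $\chi$ equal to $0$ near $\Gamma$ and to $1$ near $Z$,
and set
\[
K_j=H^s+\chi\cdot(K'-H^s),
\]
where $\varphi_{K'}$ is strongly non-degenerate and $K'$ is close to
$H^s$. A trajectory of $K_j$ of period $k$ or $k+1$ then either comes
from $O$ or has its graph in the interior of $\{\chi=1\}$. In both cases
it is non-degenerate, and so $K_j$ is admissible. The function $G$ is
bounded away from zero on the support of $\chi$. Thus we can also ensure
that $|K_j-H^{s_j}|\leq\frac14(\min_i\Delta_i)\,G$ for all $j$, which
gives the required inequality.
\end{proof}

Assume that the partition is fine enough and that the approximations
are close enough. Then, for all $j$ and both signs, $K_j$ and $K_{j+1}$
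are $\delta$-close to $H^{s_j}$,
\begin{equation}
\label{eq:fine}
w_j<e,\qquad \|K_j^\pm-K_{j+1}^\pm\|<e/2,
\end{equation}
and, by \eqref{eq:distance} and the choice of $D$,
\begin{equation}
\label{eq:D}
\|K_i^+-K_i^-\|+\|K_j^\pm-K_{j+1}^\pm\|\leq D\quad\text{for all } i.
\end{equation}
Denote by $\Phi_j^\pm\colon\CF(K_j^\pm)\to\CF(K_{j+1}^\pm)$ the
continuation maps.

\begin{Lemma}
\label{lemma:step}
The maps $\Phi_j^\pm$ have the following properties:
\begin{itemize}
\item[(i)] $\nu(\Phi_j^\pm)\geq 0$;
\item[(ii)] $\nu(\Phi_j^\pm y)\geq w_j$ for every generator
$y\notin X^\pm$;
\item[(iii)] for every $x\in X^\pm$, we have $\Phi_j^\pm x\equiv c\,x$
with $c\in\Q$ and $c\neq 0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Write $F=K_j^\pm$, $F'=K_{j+1}^\pm$ and $\Phi=\Phi_j^\pm$. Since
$F\geq F'$, we have $\CE\geq E\geq 0$ for all broken solutions. This
proves (i).

To prove (ii), consider a broken solution starting at $y\notin X^\pm$.
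If $E\geq e$, then $\CE\geq e>w_j$. Otherwise, it is as in Lemma
\ref{lemma:low}(b). Let $u$ be its component going from $F$ to $F'$. By
\eqref{eq:energy} and Lemma \ref{lemma:approx},
\[
\CE\geq\CE(u)\geq\tfrac12\Delta_j\int_\R\beta'(r)\,
\CG^\pm\big(u(r,\cdot)\big)\,dr\geq w_j.
\]

For (iii), let $\Phi'=\Phi_{F',F}$. By Lemma \ref{lemma:low} and
\eqref{eq:fine}, a broken solution between $F$ and $F'$, in either
direction, with one end at $x$ either has both ends at $x$ and $\CE=0$,
or has $\CE>e/2$. Hence
\[
\Phi x\equiv c\,x\quad\text{and}\quad x^*\Phi'\equiv c'x^*
\]
for some $c,c'\in\Q$. By the same lemma and (F1), $\nu(\p x)\geq e$ and
$\nu(x^*\p)\geq e$ in $\CF(F)$. By (F3) and \eqref{eq:fine},
$\Phi'\Phi-\id=\p h+h\p$ with $\nu(h)>-e$. Therefore,
\[
c'c-1\equiv x^*(\Phi'\Phi-\id)x=(x^*\p)\,hx+x^*h\,(\p x)\equiv 0,
\]
and $c\neq 0$.
\end{proof}

Continuation maps preserve types. Thus (i) and (ii) have the following
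consequence.
\begin{itemize}
\item[$(*)$] On the span of the generators of any type not represented
in $X^\pm$, the composition $\Phi^\pm_{l-1}\cdots\Phi^\pm_i$ has
valuation at least $w_i+\dots+w_{l-1}$.
\end{itemize}

\subsection{Proof of Theorem \ref{thm:almost}}
\label{sec:pf-almost}

Assume that \eqref{eq:goal} fails. As the partition is refined,
$\sum w_j$ converges to $\frac12\int_If>6D$, while $\max w_j\to 0$. Hence
we can choose the partition and indices $0<i<l<m$ so that each of the
three sums
\[
\sum_{j<i}w_j,\qquad\sum_{i\leq j<l}w_j,\qquad\sum_{j\geq l}w_j
\]
is greater than $2D$. Set
\[
P=\Phi^-_{i-1}\cdots\Phi^-_0,\qquad
Q^\pm=\Phi^\pm_{l-1}\cdots\Phi^\pm_i,\qquad
R=\Phi^-_{m-1}\cdots\Phi^-_l.
\]

\smallskip\noindent\emph{Step 1: An approximate cycle and an approximate
cocycle.} Pick $x\in X^-$. Define a chain $z\in\CF(K_i^-)$ and a linear
functional $\zeta$ on $\CF(K_l^-)$ by
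\[
z=Px\quad\text{and}\quad\zeta=x^*R.
\]
Both have non-negative valuation. By Lemma \ref{lemma:step}(i) and
(iii), $RQ^-Px$ is congruent to a non-zero rational multiple of $x$.
Thus
\begin{equation}
\label{eq:unit}
\nu\big(\zeta Q^-z\big)=0.
\end{equation}
Next, $\p z=P(\p x)$ and $\zeta\p=(x^*\p)R$. The chain $\p x$ and the
functional $x^*\p$ have positive valuation and involve only generators
of parity opposite to that of $x$. This parity is not represented in
$X^-$. By $(*)$,
\begin{equation}
\label{eq:approx-cycle}
\nu(\p z)>2D\quad\text{and}\quad\nu(\zeta\p)>2D.
\end{equation}

\smallskip\noindent\emph{Step 2: Passing through the next iterate.}
Consider the continuation maps
\[
\Psi_j\colon\CF(K_j^-)\to\CF(K_j^+)\quad\text{and}\quad
\Psi'\colon\CF(K_l^+)\to\CF(K_l^-).
\]
By \eqref{eq:D}, they have valuation at least $-D$. By (F3) and
\eqref{eq:D}, both $\Phi_j^+\Psi_j$ and $\Psi_{j+1}\Phi_j^-$ are
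homotopic to the continuation map from $K_j^-$ to $K_{j+1}^+$, through
homotopies of valuation at least $-D$. We have the telescoping identity
\[
Q^+\Psi_i-\Psi_lQ^-=\sum_{j=i}^{l-1}
\Phi^+_{l-1}\cdots\Phi^+_{j+1}\,
\big(\Phi_j^+\Psi_j-\Psi_{j+1}\Phi_j^-\big)\,
\Phi^-_{j-1}\cdots\Phi^-_i.
\]
The outer factors are chain maps of non-negative valuation, and the
valuation of a sum is at least the minimum of the valuations of its
terms. Hence the left-hand side is null-homotopic through a homotopy of
valuation at least $-D$, regardless of the number of terms. Furthermore,
$\Psi'\Psi_l$ is homotopic to the identity through a homotopy of
valuation at least $-2D$. Therefore,
\begin{equation}
\label{eq:homotopy}
\Psi'Q^+\Psi_i-Q^-=\p h+h\p\quad\text{with}\quad\nu(h)\geq-2D.
\end{equation}

\smallskip\noindent\emph{Step 3: The contradiction.} By
\eqref{eq:homotopy},
\[
\zeta Q^-z=\zeta\Psi'Q^+\Psi_iz-(\zeta\p)\,hz-\zeta h\,(\p z).
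\]
The last two terms have positive valuation by \eqref{eq:approx-cycle}.
The chain $\Psi_iz$ is a combination of generators having the type of
$x$. By \eqref{eq:types}, this type is not represented in $X^+$, and so
$(*)$ applies to $Q^+$. It gives
\[
\nu\big(\zeta\Psi'Q^+\Psi_iz\big)>-D+2D-D=0.
\]
Thus $\nu(\zeta Q^-z)>0$, contrary to \eqref{eq:unit}. This proves
\eqref{eq:goal}, and hence the theorem. \qed

\subsection{Proofs of Theorems \ref{thm:homoclinic} and \ref{thm:torus}}
\label{sec:pf-generic}

We begin with a well-known perturbation.

\begin{Lemma}
\label{lemma:transverse}
Let $z$ be homoclinic to a hyperbolic periodic orbit $O$ of a
symplectomorphism $\psi$. There are Hamiltonian diffeomorphisms $\chi$,
arbitrarily $C^\infty$-close to the identity and supported away from
$O$, such that $z$ is a transverse homoclinic point of $\chi\psi$.
\end{Lemma}

\begin{proof}
The orbit of $z$ accumulates only on $O$. Hence there is a closed
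Darboux ball centered at $z$ which contains no other point of the
closure of this orbit. Let $\chi$ be generated by a small quadratic
Hamiltonian cut off inside the ball. Then $\chi(z)=z$, and
$A=D\chi(z)$ can be any symplectic linear map close to the identity.
Passing from $\psi$ to $\chi\psi$ leaves the orbit of $z$ and the space
$T_zW^s(O)$ unchanged, and replaces $T_zW^u(O)$ by $A\,T_zW^u(O)$. These
two subspaces are Lagrangian, and so they are transverse for an open and
dense set of maps $A$.
\end{proof}

Let $O$ be a hyperbolic periodic orbit of $\varphi\in\Ham(M)$ which is not
neutral. Choose $H$ generating $\varphi$ for which $O$ is not neutral.
Theorem \ref{thm:almost} and Lemma \ref{lemma:transverse} give the
following.
\begin{itemize}
\item[$(**)$] There are Hamiltonian diffeomorphisms, arbitrarily
$C^\infty$-close to $\varphi$, for which $O$ is a hyperbolic periodic
orbit with a transverse homoclinic point.
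\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:homoclinic}]
Fix $p\geq 1$. The maps $\varphi$ with $\varphi^p$ non-degenerate form an
open and dense set. On this set, let $n_p(\varphi)$ be the number of
hyperbolic orbits of minimal period $p$ which have a transverse
homoclinic point. The function $n_p$ is integer-valued, locally bounded
and lower semi-continuous. Hence it is locally constant on an open and
dense set $\mathcal R_p$.

Suppose that some $\varphi\in\mathcal R_p$ had a non-neutral hyperbolic
orbit of minimal period $p$ with no transverse homoclinic point. Since
the orbits counted by $n_p(\varphi)$ persist, $(**)$ would yield maps
$\psi$ arbitrarily close to $\varphi$ with $n_p(\psi)>n_p(\varphi)$. This
is impossible. Thus the theorem holds on $\bigcap_p\mathcal R_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
By the previous argument, it is enough to show the following. If $O$ is
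a hyperbolic orbit of $\varphi\in\Symp_0(\T^{2n})$ of minimal period
$p$, then the continuation of $O$ has a transverse homoclinic point for
some maps arbitrarily close to $\varphi$.

Denote by $\rho_v$ the translation by $v\in\R^{2n}$. Translations realize
all values of the flux, and so $\varphi$ is the composition of some
$\rho_v$ with a Hamiltonian diffeomorphism. Hence $\varphi$ is the
time-one map of the flow $\varphi^t$ of a vector field $v+X_H$, with $H$
one-periodic. Perturbing $v$ and replacing $O$ by its continuation, we
can assume that $qv\in\Z^{2n}$ and $v\notin\Z^{2n}$, where $q$ is a large
prime not dividing $p$.

Let $G\geq 0$ vanish exactly on the graph of $O$ for the flow
$\varphi^t$, and let $\varphi_s^t$ be the flow of $v+X_{H+sG}$. Then
$\rho_{-tv}\varphi_s^t$ is the Hamiltonian flow of
$\tilde H+s\tilde G$, where
\[
\tilde H_t(z)=H_t(z+tv)\quad\text{and}\quad\tilde G_t(z)=G_t(z+tv).
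\]
These Hamiltonians are $q$-periodic in time, and the time-$q$ map is the
$q$th iterate of $\varphi_s^1$. The set $O$ is a single orbit of
$\varphi^q$, of minimal period $p$, and $\tilde G$ vanishes exactly on its
graph.

This orbit is not neutral for $\tilde H$. That is clear when $p>1$. When
$p=1$, the corresponding loop has homology class $q(w-v)\neq 0$, where
$w\in\Z^{2n}$ is the class of the loop $\varphi^t(O)$, $t\in S^1$. After
rescaling time, Theorem \ref{thm:almost} provides arbitrarily small $s$
for which $(\varphi_s^1)^q$, and hence $\varphi_s^1$, has a point
homoclinic to $O$. It remains to apply Lemma \ref{lemma:transverse}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:entropy}}
\label{sec:pf-entropy}

We use the following consequence of the Birkhoff--Lewis--Moser theorem;
see \cite{Mo} and \cite[Prop.\ 8.2]{Ar}, and also
\cite[Sect.\ 4.1]{CGG:Spectral}. \emph{A Hamiltonian diffeomorphism with
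a non-degenerate, non-hyperbolic periodic point can be
$C^\infty$-approximated by Hamiltonian diffeomorphisms with infinitely
many hyperbolic periodic points.}

Let $\varphi$ be a strongly non-degenerate map outside $\overline{\CH}$.
Suppose that it has a non-hyperbolic periodic point. Then some nearby
$\psi\notin\overline{\CH}$ has infinitely many hyperbolic periodic
points. We can assume that $\psi$ is non-degenerate, so that only
finitely many of these points are fixed. Then $\psi\in\overline{\CH}$ by
$(**)$, a contradiction. Thus all periodic points of $\varphi$ are
hyperbolic. By $(**)$ again, all of them are neutral fixed points, and
so there are finitely many. This proves the last assertion of the
theorem.

Assume now that $\CH$ is not dense. Then a map $\varphi=\varphi_H$ as
above exists. All contractible one-periodic trajectories of $H$ have
index zero. By (F4), $\Ho_i(M;\Q)=0$ unless $i\equiv n$ modulo $2N$.
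Since $\Ho_0(M;\Q)$ and $\Ho_2(M;\Q)$ are non-zero, we conclude that
$N=1$, that $n$ is even, and that the odd homology vanishes. Hence none
of the conditions (i)--(iii) holds.

It remains to rule out (iv) when $N=1$. By a theorem of Ginzburg and
G\"urel, \cite{GG:Rev}, a closed symplectic manifold which admits a
Hamiltonian diffeomorphism with finitely many periodic points carries a
class $A\in\pi_2(M)$ with $\omega(A)>0$ and $c_1(A)>0$. Thus
$\kappa>0$.

Every contractible fixed point of $\varphi$ has a capping of index zero.
The action of this capping is well defined since $M$ is monotone. These
actions can be made pairwise distinct by a small perturbation: we add to
$H$ a function which equals a different constant near the graph of each
fixed point. The property of having distinct actions is open among
non-degenerate maps. Therefore, we can find a strongly non-degenerate
map outside $\overline{\CH}$ with this property. This contradicts
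Proposition \ref{prop:monotone} below and completes the proof. \qed

\subsection{The monotone case}
\label{sec:monotone}

\begin{Proposition}
\label{prop:monotone}
Assume that $[\omega]=\kappa\,c_1(TM)$ on $\pi_2(M)$ with $\kappa>0$,
and that $N=1$. Suppose that all periodic points of $\varphi=\varphi_H$
are even hyperbolic fixed points, and that there are finitely many of
them. Let $x_1,\dots,x_r$ be the contractible one-periodic trajectories
of $H$, equipped with cappings of index zero. Then the actions
$a_1,\dots,a_r$ of these capped trajectories are not pairwise distinct.
\end{Proposition}

In this section we use the $\Z$-graded Floer complex of capped
contractible trajectories over the ring $\Lambda'=\F_2[q,q^{-1}]$. The
variable $q$ lowers the index by two and the action by $\kappa$. Let
$\QH=\Ho_*(M;\F_2)\otimes\Lambda'$ be the quantum homology, with product
$*$. Let $h$ now denote a variable of degree $-1$ which does not affect
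the action. We recall the facts we need, in homological conventions.
Since $M$ is monotone, all maps below are polynomial in $h$.

\begin{itemize}
\item[(S1)] The PSS isomorphism between $\QH$ and the Floer homology
turns multiplication by $\alpha\in\Ho_{2n-2d}(M;\F_2)$ into the cap
product. The latter has degree $-2d$ and does not increase the action;
\cite{PSS}.

\item[(S2)] Let $\psi$ and $\psi^2$ be non-degenerate. The module
$\CF(\psi^2)[h]$ carries the $\Z_2$-equivariant differential, and its
homology is isomorphic to $\QH[h]$ as a $\Lambda'[h]$-module. On cycles,
the equivariant pair-of-pants product $c\mapsto\wp(c\otimes c)$ induces
the quantum Steenrod square $\St\colon\QH\to\QH[h]$. For a capped
trajectory $x$, the chain $\wp(x\otimes x)$ is homogeneous of degree
$2\mu(x)-n$ and has the form
\[
\wp(x\otimes x)=h^{\mu(x^2)-2\mu(x)+n}\,x^2+\dots,
\]
where the dots stand for terms of action strictly less than that of
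$x^2$. These results are due to Seidel, \cite{Se}, and Wilkins,
\cite{Wi1,Wi2}; for closed monotone manifolds, see
\cite{CGG:Steenrod,Sh}.

\item[(S3)] The map $\St$ is additive, and
$\St(q\alpha)=q^2\St(\alpha)$. For every $\alpha\in\QH$ there is a
$\Lambda'[h]$-linear endomorphism $\Sigma_\alpha$ of $\QH[h]$ such that
$\Sigma_\alpha\St(\alpha')=\St(\alpha*\alpha')$ for all $\alpha'$. Modulo
$h$, it is the multiplication by $\alpha*\alpha$. These are the
operations of Seidel and Wilkins, \cite{SW}.
\end{itemize}

\begin{proof}
Assume that $a_1<\dots<a_r$. For every $k$, all generators of
$\CF(\varphi^k)$ are even, and so the differential vanishes. It follows
that $n$ is even, that $\Ho_*(M;\F_2)$ is concentrated in even degrees,
and that it has dimension $r$. Consequently, $x_1^k,\dots,x_r^k$ form a
basis of $\CF(\varphi^k)$. They have index zero and actions
$ka_1,\dots,ka_r$. The equivariant differential on
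$\CF(\varphi^{2k})[h]$ also vanishes, because the complex and its
homology have the same rank.

Fix $k$ such that $k(a_{j+1}-a_j)>n\kappa$ for all $j$. Setting $q=1$, we
obtain a commutative $r$-dimensional $\F_2$-algebra $V=\QH/(q-1)$ with
basis $x_j^k$. The $\F_2[h]$-module $V[h]$ has basis $x_j^{2k}$. Put
\[
V_j=\operatorname{span}_{\F_2}\big(x_1^k,\dots,x_j^k\big)\subset V,
\qquad
\hat V_j=\operatorname{span}_{\F_2[h]}\big(x_1^{2k},\dots,x_j^{2k}\big)
\subset V[h].
\]

By (S1), the cap product of $x_j^k$ with a class in $\Ho_{2n-2d}(M;\F_2)$
is a sum of terms $q^dx_i^k$ with $ka_i-d\kappa\leq ka_j$. Since
$d\leq n$, this forces $i\leq j$. Thus each $V_j$ is an ideal.

By (S2), $\wp(x_j^k\otimes x_j^k)$ is the sum of $h^nx_j^{2k}$ and terms
$h^{n-2d}q^dx_i^{2k}$ with $2ka_i-d\kappa<2ka_j$. Since $2d\leq n$, again
$i\leq j$; and $d>0$ when $i=j$. Hence
\begin{equation}
\label{eq:St}
\St(x_j^k)=P_j(h)\,x_j^{2k}\pmod{\hat V_{j-1}},
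\qquad\text{where }\deg P_j=n.
\end{equation}
In particular, $\hat V_j$ consists precisely of the elements of $V[h]$
which have a non-zero multiple in the $\F_2[h]$-span of $\St(V_j)$.

We claim that $V$ has no non-zero nilpotents. Suppose that
$\alpha\neq 0$ and $\alpha*\alpha=0$. Let $j$ be the least index with
$\alpha\in V_j$. Let $i$ be the least index with
$\alpha*V_i\not\subset V_{j-1}$; it exists because $V$ is unital. Then
\[
\alpha*V_i\subset V_j,\qquad\alpha*V_{i-1}\subset V_{j-1},\qquad
\alpha*x_i^k=x_j^k\pmod{V_{j-1}}.
\]
By (S3) and the above description of the modules $\hat V_j$, the operator
$\Sigma_\alpha$ sends $\hat V_i$ into $\hat V_j$ and $\hat V_{i-1}$ into
$\hat V_{j-1}$. Hence $\Sigma_\alpha x_i^{2k}=g(h)\,x_j^{2k}$ modulo
$\hat V_{j-1}$ for some polynomial $g$. Applying $\Sigma_\alpha$ to
$\St(x_i^k)$ and using \eqref{eq:St}, we obtain $gP_i=P_j$. Since $P_i$
and $P_j$ have the same degree, $g=1$. On the other hand,
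$\Sigma_\alpha$ vanishes modulo $h$, because $\alpha*\alpha=0$. Thus
$g(0)=0$. This contradiction proves the claim.

Therefore, $V$ is a product of fields. Since it has a complete flag of
ideals, each of these fields is $\F_2$. Thus every element of $V$ is
idempotent, and in particular $[pt]*[pt]=[pt]$. However, the coefficient
of $[pt]$ in the quantum product of two classes of $\Ho_*(M;\F_2)$ is
their ordinary intersection number, and $[pt]\cdot[pt]=0$. This
contradiction proves the proposition.
\end{proof}

\end{document}
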